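\documentclass[11pt, oneside]{amsart}

\usepackage{amsthm,amsmath,amsfonts,amssymb}

\newtheorem{theirtheorem}{Theorem}
\renewcommand{\thetheirtheorem}{\Alph{theirtheorem}}
\newtheorem{theorem}{\textbf{Theorem}}[section]
\newtheorem{lemma}[theorem]{\textbf{Lemma}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[The Riesz--Sobolev inequality in hyperbolic geometry]{The Riesz--Sobolev Inequality and its Inverse Problem in the Hyperbolic Plane and Hyperbolic Three-Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{52A40, 26D15, 11P70, 43A85}
\keywords{Brunn--Minkowski, Riesz--Sobolev, sumset, hyperbolic space, rearrangement}

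\begin{abstract}
The Riesz--Sobolev inequality strengthens the Brunn--Minkowski bound by counting the representations of the elements of a sumset. In hyperbolic space, its counterpart is classical when one of the three sets involved is already a ball. We remove this restriction in dimensions $2$ and $3$. If $X$ and $Y$ are sets of points and $D$ is a set of isometries, all of prescribed measure, then
$$\int_D|X\cap gY|\,dg$$
is largest when all three sets are balls. When the three radii satisfy the strict triangle inequalities, there are no other extremal triples. The proof passes through a sharp inequality for the action of M\"obius maps on pairs of densities. It also shows that rearranging a density on $\mathrm{PSL}_2(\R)$ or $\mathrm{PSL}_2(\mathbb C)$ can only increase its convolution norms and decrease its Lyapunov exponent.
\end{abstract}

\maketitle

\section{Introduction}

Let $A,\,B\subseteq\R^n$ be nonempty compact sets, let $A+B$ be their sumset, and write $|\cdot|$ for Lebesgue measure. The Brunn--Minkowski bound
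$$|A+B|^{1/n}\geq |A|^{1/n}+|B|^{1/n}$$
can be strengthened in several ways, and each stronger bound has its own inverse problem. Bonnesen's bounds take a projection or a maximal section into account. Their extremal convex bodies were found by Freiman, Grynkiewicz, Serra and Stanchescu \cite{FGSS} and by B\"or\"oczky and Serra \cite{BS}. Another strengthening, due to Riesz \cite{Riesz} and Sobolev \cite{Sobolev}, limits how many of the sums can fall into a third set of given size. Its inverse problem was solved by Burchard \cite{Burchard}.

\begin{theirtheorem}[Riesz--Sobolev, Burchard]\label{RS}
If $X,\,Y,\,D\subseteq \R^n$ have finite measure and $X^*,\,Y^*,\,D^*$ are the centered balls of the same measures, then
$$\int_D|X\cap(z+Y)|\,dz\leq \int_{D^*}|X^*\cap (z+Y^*)|\,dz.$$
If the three radii satisfy the strict triangle inequalities, then equality forces $X$, $Y$ and $D$ to be homothetic ellipsoids, up to null sets.
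\end{theirtheorem}

The choice $X=D+Y$ returns the Brunn--Minkowski bound. Pollard's Theorem \cite{Pollard} plays the same role modulo a prime, and compact connected abelian groups are treated in \cite{CI}.

\medskip

In a curved space, the translations in Theorem \ref{RS} have to be replaced by isometries. Let $\Hy^n$ be hyperbolic space of curvature $-1$, with a base point $o$. We write $|X|$ for volume and $B(p,r)$ for the open ball about $p$, and we put $B(r)=B(o,r)$ and $V(r)=|B(r)|$. Let $G$ be the group of orientation preserving isometries, so that $G=\mathrm{PSL}_2(\R)$ for $n=2$ and $G=\mathrm{PSL}_2(\mathbb C)$ for $n=3$. Its Haar measure, also denoted by $|\cdot|$, is normalized so that
$$D(\rho)=\{g\in G\mid \dist(o,go)<\rho\}$$
has measure $V(\rho)$. For measurable $X,\,Y\subseteq\Hy^n$ and $D\subseteq G$, let
$$T(X,Y,D)=\int_D|X\cap gY|\,dg.$$
Two-point symmetrization gives the following result; see \cite{BT, Beckner, BSch}.

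\begin{theirtheorem}\label{two-point}
If $|X|=V(r)$ and $|D|=V(\rho)$, then, for every $s>0$,
$$T(X,B(s),D)\leq T(B(r),B(s),D(\rho)).$$
\end{theirtheorem}

That method needs one of the sets to be a ball from the start. The usual proof of Theorem \ref{RS} is not available either, since it symmetrizes all three sets along parallel lines. Burchard \cite[Section 1]{Problems} asked for a version in which all three sets vary, on spheres and possibly on other homogeneous spaces. For semisimple groups, Ionescu \cite{Ion1,Ion2} proved rearrangement inequalities that hold up to a constant factor. The Brunn--Minkowski inequality of Jing, Tran and Zhang \cite{JTZ} and the Young inequality of Wu and Yang \cite{WY} are sharp on the groups considered here, but they are homogeneous bounds with Euclidean constants and do not register the curvature.

\medskip

Our main result is the full inequality in dimensions $2$ and $3$, together with its inverse theorem.

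\begin{theorem}\label{main}
Let $n\in\{2,3\}$. Let $X,\,Y\subseteq \Hy^n$ and $D\subseteq G$ be measurable, with $|X|=V(r)$, $|Y|=V(s)$ and $|D|=V(\rho)$. Then
\be\label{main-bound}T(X,Y,D)\leq T(B(r),B(s),D(\rho)).\ee
If $|r-s|<\rho<r+s$, then equality holds if and only if there are $p,\,q\in\Hy^n$ such that, up to null sets,
$$X=B(p,r),\qquad Y=B(q,s),\qquad D=\{g\in G\mid \dist(p,gq)<\rho\}.$$
\end{theorem}

Outside this range of radii, the right side of \eqref{main-bound} is the trivial bound, namely the least of $|X||Y|$, $|X||D|$ and $|Y||D|$. Integration over level sets extends \eqref{main-bound} to three nonnegative functions. As in $\R^n$, it contains a sumset bound: for compact $D$ and $Y$ of positive measure, the choice $X=DY$ gives $|DY|\geq V(\rho+s)$.

The curvature enters the proof through an inequality at infinity. Let $S$ be the boundary sphere of $\Hy^n$, with the round metric and the probability measure $d\xi$ seen from $o$. Let $J_g$ be the Jacobian of the M\"obius map $g:S\to S$. By a \emph{density} we mean a nonnegative integrable function.

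\begin{theorem}\label{boundary}
Let $n\in\{2,3\}$, let $D\subseteq G$ have measure $V(\rho)$, and let $\nu_1,\,\nu_2$ be densities on $S$ with integrals $a$ and $b$. Then
$$\int_D\int_S\min\{\nu_1(g\xi)J_g(\xi),\nu_2(\xi)\}\,d\xi\,dg\leq \int_{D(\rho)}\int_S\min\{aJ_g(\xi),b\}\,d\xi\,dg.$$
\end{theorem}

For a density $\varphi$ on $G$, let $\varphi^*$ be the equimeasurable function whose level sets have the form $D(\rho)$. If $\varphi$ is a probability density and $\log\|g\|$ has finite mean, let
$$\gamma(\varphi)=\lim_{k\to\infty}\frac1k\,\mathbb E\log\|g_k\cdots g_1\|$$
be the Lyapunov exponent of independent matrices with this law. Furstenberg \cite{Furstenberg} showed that $\gamma(\varphi)>0$. We derive from Theorem \ref{boundary} the best lower bound in terms of the distribution function of $\varphi$.

\begin{theorem}\label{norms}
Let $\varphi$ be a density on $G=\mathrm{PSL}_2(\R)$ or $G=\mathrm{PSL}_2(\mathbb C)$.
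\begin{itemize}
\item[(a)] For $1<p<\infty$, the norm of convolution by $\varphi$ on $L^p(G)$ is at most that of convolution by $\varphi^*$.
\item[(b)] If $\int\varphi=1$ and $\int\varphi(g)\log\|g\|\,dg<\infty$, then $\gamma(\varphi)\geq\gamma(\varphi^*)$. In particular, if $G=\mathrm{PSL}_2(\R)$ and $\varphi\leq 1/(4\pi v)$, then we have the sharp bound
$$2\gamma(\varphi)\geq \left(1+\frac1v\right)\log(1+v)-1.$$
\end{itemize}
\end{theorem}

We have not been able to treat $n\geq4$. Our derivation of Theorem \ref{main} from Theorem \ref{boundary}, including the case of equality, is valid in every dimension. The proof of Theorem \ref{boundary}, however, uses the conformal geometry of the circle and the $2$-sphere.

\section{The Riesz--Sobolev Bound for $n=2$ and $n=3$}\label{sec-bound}

This section contains the proofs of Theorem \ref{boundary} and of \eqref{main-bound}. We put $m=n-1$ and let $K$ be the stabilizer of $o$, with Haar probability measure $dk$. We also fix elements $g_p\in G$ with $g_po=p$, depending smoothly on $p$. The group $G$ is unimodular, and $dg=dp\,dk$ when $g=g_pk$.

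\subsection{Hyperbolic Basics}

A \emph{kernel} is an integrable Borel function $\varphi:G\to[0,1]$, and we write $|\varphi|=\int\varphi$. For functions $f$ and $h$ on $\Hy^n$, let
\begin{align*}
T_\varphi(f,h)&=\int_G\varphi(g)\int f(gq)h(q)\,dq\,dg=\iint R(p,q)f(p)h(q)\,dp\,dq,\\
R(p,q)&=\int_K\varphi(g_pkg_q^{-1})\,dk.
\end{align*}
Then $0\leq R\leq 1$, and $R$ has integral $|\varphi|$ in either variable.

If $\varphi$ is smooth with compact support, then $R$ is smooth and tends to $0$ at infinity in $\Hy^n\times\Hy^n$. Indeed, the only $k$ that contribute are those carrying $g_q^{-1}o$ to within a bounded distance of $g_p^{-1}o$. These have small measure once $p$ or $q$ is far from $o$.

For $a,\,b\geq0$, let
$$U_\varphi(a,b)=\sup\Big\{T_\varphi(f,h)\;\Big|\; 0\leq f,h\leq 1,\ \int f\leq a,\ \int h\leq b\Big\}.$$
This function is Lipschitz, as one sees by scaling $f$ and $h$, and it vanishes on the axes. We will compare it with
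$$W(a,b)=W_\rho(a,b)=T(B(r),B(s),D(\rho)),\qquad a=V(r),\quad b=V(s).$$

To describe the derivatives of $W$ for $a,\,b>0$, let $c$ be the point of $[-1,1]$ nearest to
$$\frac{\cosh r\cosh s-\cosh\rho}{\sinh r\sinh s}.$$
Let $x$ be the first coordinate of a uniformly distributed unit vector in $\R^n$, and put
$$P=\mathbb P(x>c),\qquad Q=\mathbb E(x1_{x>c})\geq0,\qquad \lambda_0=V'(s)/V'(r).$$
Then
\be\label{model}W_{ab}=P,\qquad W_{aa}=-\lambda_0Q,\qquad W_{bb}=-Q/\lambda_0.\ee
For the first formula, the law of cosines shows that the kernel $1_{D(\rho)}$ has $R(p,q)=P$ when $\dist(o,p)=r$ and $\dist(o,q)=s$. It follows that
\be\label{Wa}W_a=|B(s)\cap B(p,\rho)|,\qquad\mbox{where }\dist(o,p)=r.\ee
Now move the center of $B(s)$ away from $p$ at unit speed. The point of its boundary at angle $\vartheta$ from the direction of $p$ has normal velocity $-\cos\vartheta$. Hence $\partial_rW_a=-V'(s)Q$, which is the second formula, and the third is symmetric.

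Thus $W$ is $C^2$ on the open quadrant. On the connected open set
$$\cA=\{(a,b)\mid |r-s|<\rho<r+s\},$$
we have $|c|<1$, and $Q$, $W_a$ and $W_b$ are positive.

\medskip

Let $\Pi(p,\xi)$ be the Poisson kernel, normalized by $\Pi(o,\cdot)=1$. We recall that
\be\label{poisson}\int_S\Pi(p,\xi)\,d\xi=1,\quad J_g(\xi)=\Pi(g^{-1}o,\xi),\quad \Pi(gq,g\xi)J_g(\xi)=\Pi(q,\xi).\ee
For densities $\nu_1,\,\nu_2$ on $S$, let
$$I_\varphi(\nu_1,\nu_2)=\int_G\varphi(g)\int_S\min\{\nu_1(g\xi)J_g(\xi),\nu_2(\xi)\}\,d\xi\,dg.$$
Let $F_\varphi(a,b)$ be the supremum of $I_\varphi$ over densities with integrals $a$ and $b$. It is Lipschitz, homogeneous of degree one, and at most $|\varphi|\min\{a,b\}$.

Let $Z=Z_\rho(a,b)$ denote the right side of the bound in Theorem \ref{boundary}. To compute it, use the upper half-space $\{(x,y)\mid x\in\R^m,\ y>0\}$ with $o=(0,1)$. There the volume is $y^{-m-1}dx\,dy$, and
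\be\label{halfspace}\Pi((x,y),u)=\left(\frac{y(1+|u|^2)}{y^2+|x-u|^2}\right)^m,\qquad \Pi((x,y),\infty)=y^m.\ee
Writing $v_m$ for the volume of the unit ball of $\R^m$, we get by rotation invariance
\be\label{Z}
\begin{aligned}
Z_\rho(a,b)&=\int_{B(\rho)}\min\{a\Pi(z,\infty),b\}\,dz\\
&=v_m\int_{e^{-\rho}}^{e^\rho}\min\{ay^m,b\}\,(2y\cosh\rho-y^2-1)^{m/2}\,\frac{dy}{y^{m+1}}.
\end{aligned}\ee
This function is concave and homogeneous. Put $y_0=(b/a)^{1/m}$. If $y_0\notin(e^{-\rho},e^\rho)$, then $Z=V(\rho)\min\{a,b\}$. If $y_0\in(e^{-\rho},e^\rho)$, then $Z$ is smooth near $(a,b)$, with $Z_a,\,Z_b>0$ and $Z_{aa}<0$.

In the latter case, when $n=3$, let $\omega(y)=2\cosh\rho-y-y^{-1}$. Differentiating \eqref{Z} gives
\be\label{Z3}
\begin{aligned}
-a^2Z_{aa}&=\frac\pi2\sqrt{ab}\;\omega(y_0),\\
V(\rho)-Z_a-Z_b&=\pi\int_{e^{-\rho}}^{y_0}\omega(y)(y^{-2}-1)\,dy=\frac\pi2\,\omega(y_0)^2.
\end{aligned}\ee

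\medskip

Finally, define an operator on smooth functions on $S$ by $\cP=(-\Delta)^{1/2}$ if $n=2$ and $\cP=-\frac12\Delta$ if $n=3$. For $n=3$, the function $1+\cP w$ is the curvature density of the conformal metric with area density $e^w$. For $n=2$, it is the geodesic curvature density of the flat conformal metric on the disc with boundary length density $e^w$. Pulling these metrics back by $g\in G$ gives
\be\label{covariance}1+\cP(w\circ g+\log J_g)=J_g\cdot(1+\cP w)\circ g.\ee
We will use the inequalities of Lebedev--Milin ($n=2$) and Onofri ($n=3$); see \cite{Onofri, OPS}. For smooth $w$, they state that
\be\label{onofri}\log\int_Se^w\leq\int_Sw+\frac12\int_Sw\,\cP w.\ee
For $n=2$, we also need Douglas's formula
\be\label{douglas}\int_Su\,\cP w=\iint\frac{(u(\xi)-u(\xi'))(w(\xi)-w(\xi'))}{|\xi-\xi'|^2}\,d\xi\,d\xi',\ee
where $|\xi-\xi'|$ is the chordal distance on the unit circle.

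\subsection{The Main Lemmas}

The argument has two parts. We first show that $U_\varphi-W$ obeys a maximum principle in the variables $(a,b)$, so that only large sets matter. We then study large sets on the sphere at infinity.

The first lemma gives the maximum principle. Differential inequalities for extremal values go back to Baernstein's star function \cite{Baernstein} and to the work of Bavard and Pansu on isoperimetric profiles \cite{BP}. Here the source of the inequality is that $K$ distributes the angle between two tangent vectors uniformly. No relation between $\rho$ and $|\varphi|$ is assumed.

\begin{lemma}\label{comparison}
Let $\Omega\subseteq(0,\infty)^2$ be bounded and open, and let $\psi\in C^2(\Omega)\cap C(\overline\Omega)$. Suppose that, at each point of $\Omega$, both first derivatives of $\Theta=W_\rho+\psi$ are positive and
\be\label{strict}L_\lambda\psi:=\frac{\psi_{aa}}{\lambda}+2c\,\psi_{ab}+\lambda\psi_{bb}<Q\left(\frac\lambda{\lambda_0}+\frac{\lambda_0}\lambda-2\right)\quad\mbox{for all }\lambda>0.\ee
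Then, for every kernel $\varphi$, the maximum of $U_\varphi-\Theta$ over $\overline\Omega$ is attained on $\partial\Omega$.
\end{lemma}

\begin{proof}
For $\eps>0$, define $U_\varphi^\eps$ in the same way as $U_\varphi$, but using the functional
$$T^\eps(f,h)=T_\varphi(f,h)-\frac\eps2\int(f^2+h^2).$$
It is again Lipschitz, and $|U_{\tilde\varphi}^\eps-U_\varphi|\leq(\eps+\|\tilde\varphi-\varphi\|_1)(a+b)$. The conclusion of the lemma passes to uniform limits. It therefore suffices to show that $U_\varphi^\eps-\Theta$ has no local maximum in $\Omega$ when $\varphi$ is smooth with compact support.

Suppose that $(a,b)$ is such a local maximum. Since $R$ vanishes at infinity, $T_\varphi$ is continuous along weak-$*$ convergent sequences of admissible pairs. Thus $U_\varphi^\eps(a,b)$ is attained by some $(f,h)$. We have $\int f=a$, since otherwise decreasing $a$ slightly would decrease $\Theta$ and leave $U_\varphi^\eps$ unchanged. Likewise $\int h=b$. Hence $(f,h)$ maximizes
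\be\label{lagr}T^\eps(f,h)-\Theta\Big(\int f,\int h\Big)\ee
among $[0,1]$-valued pairs with integrals close to $(a,b)$.

Let $Rh(p)=\int R(p,q)h(q)\,dq=\int\varphi(g)h(g^{-1}p)\,dg$. The first variation of \eqref{lagr} gives
$$f=\min\{1,\ \eps^{-1}(Rh-\Theta_a)_+\}.$$
Since $Rh$ is smooth and vanishes at infinity, while $\Theta_a>0$, the function $f$ is Lipschitz with compact support. Its gradient is $\eps^{-1}\nabla Rh$ where $0<f<1$, and is zero a.e.\ elsewhere. The same applies to $h$. Consequently,
\be\label{kappa}\eps\int|\nabla f|^2=\eps\int|\nabla h|^2=\kappa:=\int_G\varphi(g)\int\langle\nabla f(gq),g_*\nabla h(q)\rangle\,dq\,dg.\ee

Let $M=\int|\nabla f|>0$, $N=\int|\nabla h|>0$ and $\tau=T_\varphi(|\nabla f|,|\nabla h|)$. Write $g=g_pkg_q^{-1}$ in \eqref{kappa}. For fixed $p$ and $q$, the cosine of the angle between the two gradients, as a function of $k$, is distributed like the variable $x$ used to define $P$ and $Q$. Since $0\leq\varphi\leq1$, we obtain
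\be\label{bathtub}\kappa-c\tau\leq MN\,\mathbb E(x-c)_+=MN(Q-cP).\ee

Now take the second variation of \eqref{lagr} in the direction
$$\big(|\nabla f|1_{\delta<f<1-\delta},\ \pm|\nabla h|1_{\delta<h<1-\delta}\big)$$
and let $\delta\to0$. By \eqref{kappa}, this yields
$$\pm2\tau-2\kappa\leq\Theta_{aa}M^2\pm2\Theta_{ab}MN+\Theta_{bb}N^2.$$
Average these two inequalities with weights $(1\pm c)/2$, divide by $MN$, and put $\lambda=N/M$. Then \eqref{bathtub} and \eqref{model} give
$$-2(Q-cP)\leq L_\lambda\Theta=-Q\left(\frac{\lambda_0}{\lambda}+\frac\lambda{\lambda_0}\right)+2cP+L_\lambda\psi,$$
contrary to \eqref{strict}.
\end{proof}

The next lemma reduces \eqref{main-bound} to Theorem \ref{boundary}. Part (a) is a form of Herz's majorization principle \cite{Herz}.

\begin{lemma}\label{reduction}
Let $\varphi$ be a kernel and let $\rho>0$.
\begin{itemize}
\item[(a)] We have $U_\varphi\leq F_\varphi$.
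\item[(b)] We have $W_\rho(a,b)=Z_\rho(a,b)+o(a+b)$ as $a+b\to\infty$.
\item[(c)] If $F_\varphi\leq Z_\rho$, then $U_\varphi\leq W_\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Given $0\leq f,h\leq1$, let $\nu_1=\int f(p)\Pi(p,\cdot)\,dp$ and $\nu_2=\int h(q)\Pi(q,\cdot)\,dq$. These have the same integrals as $f$ and $h$. By \eqref{poisson},
$$\nu_1(g\xi)J_g(\xi)=\int f(gq)\Pi(q,\xi)\,dq.$$
Both this quantity and $\nu_2(\xi)$ are at least $\int f(gq)h(q)\Pi(q,\xi)\,dq$. Integrating in $\xi$ and $g$ gives $T_\varphi(f,h)\leq I_\varphi(\nu_1,\nu_2)$.

(b) Fix $a,\,b>0$, and let $V(r)=La$ and $V(s)=Lb$ with $L\to\infty$. Then $s-r\to\log y_0$. As in \eqref{Wa}, the number $W_b(La,Lb)$ is the volume of the part of $B(\rho)$ within distance $r$ of the point $(0,e^s)$ of the half-space. This tends to $|B(\rho)\cap\{y>y_0\}|=Z_b(a,b)$. Integrating in $b$ gives $W(La,Lb)/L\to Z(a,b)$. These functions are uniformly Lipschitz, so the convergence is uniform on $a+b=1$.

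(c) Apply Lemma \ref{comparison} with $\Omega=(0,L)^2$ and $\psi=\delta(a+b+\sqrt a+\sqrt b)$. Condition \eqref{strict} holds because its left side is negative. By (a) and (b), we have $U_\varphi\leq W+\psi$ on $\partial\Omega$ when $L$ is large, and hence throughout $\Omega$. Let $L\to\infty$ and then $\delta\to0$.
\end{proof}

To prove Theorem \ref{boundary}, we will decrease $\rho$ until $Z_\rho$ touches $F_\varphi$. Call the pair $(\varphi,\rho)$ \emph{critical} if
\begin{itemize}
\item $\varphi$ is a smooth, compactly supported kernel which is positive on $K$;
\item $F_\varphi\leq Z_\rho$, with equality at a point $(a_0,b_0)$ satisfying $a_0+b_0=1$ and $e^{-m\rho}<b_0/a_0<e^{m\rho}$.
\end{itemize}
Our aim is to show that a critical pair has $V(\rho)\leq|\varphi|$.

For such a pair, put $\alpha=Z_a(a_0,b_0)$ and $\beta=Z_b(a_0,b_0)$. Then
\be\label{tangent}F_\varphi(a,b)\leq Z(a,b)\leq\alpha a+\beta b,\ee
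and the second inequality is strict off the ray through $(a_0,b_0)$. Since $\alpha a_0+\beta b_0\leq|\varphi|\min\{a_0,b_0\}$, we have $0<\alpha,\,\beta<|\varphi|$.

Extremal densities need not be regular, so we construct smooth approximate ones. We do this by adding a small monotone term to the Euler--Lagrange equations, as in the vanishing discount method of \cite{LPV}. Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,-1]$, $\chi(0)=\frac12$ and $\chi=1$ on $[1,\infty)$. Put $\chi_\eps(t)=\chi(t/\eps)$. In the next three lemmas, $C$ denotes positive constants independent of $\eps$.

\begin{lemma}\label{balanced}
Let $n\in\{2,3\}$ and let $(\varphi,\rho)$ be critical. For $0<\eps<1$, there are $w_1,\,w_2\in C^\infty(S)$ such that the function
$$t(g,\xi)=w_1(g\xi)+\log J_g(\xi)-w_2(\xi)$$
satisfies, for all $\zeta,\,\xi\in S$,
\begin{align}
\int\varphi(g)\big(1-\chi_\eps(t(g,g^{-1}\zeta))\big)\,dg&=\alpha+\eps w_1(\zeta),\label{EL1}\\
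\int\varphi(g)\,\chi_\eps(t(g,\xi))\,dg&=\beta+\eps w_2(\xi).\label{EL2}
\end{align}
Let $\Sigma=\int(e^{w_1}+e^{w_2})$ and $\nu_i=e^{w_i}/\Sigma$, and let $a=\int\nu_1$ and $b=\int\nu_2$. Then the following hold as $\eps\to0$.
\begin{itemize}
\item[(a)] $(a,b)\to(a_0,b_0)$ and $I_\varphi(\nu_1,\nu_2)\to Z(a_0,b_0)$.
\item[(b)] $\eps\log\int e^{w_i}\to0$ for $i=1,2$.
\item[(c)] The quantity $\cE(g)=\int_S\chi_\eps(t)\,\cP t\,d\xi$ satisfies
$$\int\varphi(g)\cE(g)\,dg\leq|\varphi|-\alpha-\beta+o(1).$$
\end{itemize}
\end{lemma}

\begin{proof}
Fix a continuous $w_2$ and a point $\zeta$. The left side of \eqref{EL1} is a nonincreasing function $H(u)$ of the unknown $u=w_1(\zeta)$, with Lipschitz constant $\ell=|\varphi|\,\|\chi_\eps'\|_\infty$. Thus \eqref{EL1} has a unique solution $w_1$, which is continuous.

Suppose $w_2$ is changed by at most $\delta$ in the uniform norm, and the solution at $\zeta$ increases by $\eta>0$. Then
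$$\eps\eta\leq H(u+\eta-\delta)-H(u)\leq\ell(\delta-\eta)_+,$$
so $\eta\leq\delta\ell/(\ell+\eps)$. Hence $w_2\mapsto w_1$ is a strict contraction of $C(S)$. So is the map $w_1\mapsto w_2$ defined by \eqref{EL2}, and a fixed point of the composition solves both equations.

Put $\zeta=k\zeta_0$ in \eqref{EL1} and substitute $g\mapsto kg$. For fixed $u$, the left side then depends on $k$ only through $\varphi(kg)$. It is therefore smooth in $(\zeta,u)$, with $\zeta$-derivative bounded by $C$. The implicit function theorem shows that $w_1$ is smooth and $|\nabla w_1|\leq C/\eps$. The same holds for $w_2$.

Now let $\mu_1,\,\mu_2$ be any densities. Bound the minimum in $I_\varphi(\mu_1,\mu_2)$ by the convex combination with weights $1-\chi_\eps(t)$ and $\chi_\eps(t)$. By \eqref{EL1} and \eqref{EL2},
\be\label{split}I_\varphi(\mu_1,\mu_2)\leq\int(\alpha+\eps w_1)\mu_1+\int(\beta+\eps w_2)\mu_2.\ee
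Since $F_\varphi(a_0,b_0)=\alpha a_0+\beta b_0$, one of the $w_i$ has a nonnegative maximum. The gradient bound then gives $\Sigma\geq\eps^m/C$.

When $\mu_i=\nu_i$, the ratio of the two terms in the minimum is $e^t$. The convex combination thus equals the minimum if $|t|\geq\eps$, and is at most $e^\eps$ times the minimum otherwise. Jensen's inequality gives
$$\int(w_1\nu_1+w_2\nu_2)\geq\log\Sigma+a\log a+b\log b\geq\log(\Sigma/2).$$
Together with \eqref{tangent}, these facts yield
$$\alpha a+\beta b+\eps\log(\Sigma/2)\leq e^\eps I_\varphi(\nu_1,\nu_2)\leq e^\eps Z(a,b)\leq e^\eps(\alpha a+\beta b).$$
It follows that $\Sigma\leq C$, so $\eps\log\Sigma\to0$, and all terms of this chain differ by $o(1)$. Since $(a_0,b_0)$ is the only point with $a+b=1$ and $Z(a,b)=\alpha a+\beta b$, we obtain (a), and then (b).

By \eqref{covariance}, we have $\cP t=J_g\cdot(1+\cP w_1)\circ g-(1+\cP w_2)$. Using \eqref{EL1}, \eqref{EL2} and $\int\cP w_i=0$, we find
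\begin{align*}
\int\varphi\,\cE&=\int(1+\cP w_1)(|\varphi|-\alpha-\eps w_1)-\int(1+\cP w_2)(\beta+\eps w_2)\\
&=|\varphi|-\alpha-\beta-\eps\sum_{i=1}^2\int(w_i+w_i\cP w_i).
\end{align*}
As $\cP\geq0$, the bound \eqref{onofri} shows that the last integral is at least $\log\int e^{w_i}$. Thus (c) follows from (b).
\end{proof}

When $n=3$, the quantity $\cE$ is a Dirichlet integral concentrated near $t=0$. The touching condition forces $t$ to be close to $0$ often, and this makes $\cE$ large.

\begin{lemma}\label{dim3}
If $n=3$ and $(\varphi,\rho)$ is critical, then $V(\rho)\leq|\varphi|$.
\end{lemma}

\begin{proof}
We use the notation of Lemma \ref{balanced}. Integration by parts gives
$$\cE(g)=\frac12\int_S\chi_\eps'(t)|\nabla t|^2\,d\xi.$$
For each $\xi\in S$, choose (measurably) half-space coordinates with $o=(0,1)$ and $\xi=\infty$. Let $\sigma_{x,y}\in G$ be the inverse of the similarity $u\mapsto yu+x$. Every $g\in G$ is uniquely of the form $k\sigma_{x,y}$, and $dg=y^{-3}\,dk\,dx\,dy$.

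The map $\sigma_{x,y}$ fixes $\xi$, and its differential there is $y$ times the identity. By \eqref{halfspace}, the gradient of $\log\Pi((x,y),\cdot)$ at $\infty$ is $2x$ in a suitable orthonormal frame. Hence
\be\label{jet}t(g,\xi)=\log\frac{y^2\nu_1(k\xi)}{\nu_2(\xi)},\qquad \nabla t(g,\xi)=2x+v,\ee
where the vector $v$ depends on $\xi$, $k$ and $y$, but not on $x$.

For fixed $\xi$ and $k$, use the value $\tau$ of $t$ as a variable in place of $y$, and put
$$A(\xi,k,\tau)=\int_{\R^2}\varphi(k\sigma_{x,y})\,dx.$$
Since $y^{-3}dy=\frac12e^{-\tau}\big(\nu_1(k\xi)/\nu_2(\xi)\big)d\tau$, the distribution of $t$ under the measure $\varphi(g)\nu_2(\xi)\,dg\,d\xi$ has density
$$\theta(\tau)=\frac12e^{-\tau}\iint\nu_1(k\xi)A(\xi,k,\tau)\,dk\,d\xi.$$
Among $[0,1]$-valued functions of $x$ with integral $A$, the indicator of a disc centered at $-v/2$ minimizes the integral against $|2x+v|^2$. Thus
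$$\int_{\R^2}\varphi(k\sigma_{x,y})|2x+v|^2\,dx\geq\frac{2A^2}\pi.$$
Combining this with \eqref{jet}, and then using Cauchy--Schwarz and the identity $\iint\nu_1(k\xi)\nu_2(\xi)\,dk\,d\xi=ab$, we get
\be\label{energy-lower}
\begin{aligned}
\int\varphi\,\cE&\geq\frac1{2\pi}\int\chi_\eps'(\tau)e^{-\tau}\iint\frac{\nu_1(k\xi)}{\nu_2(\xi)}A^2\,dk\,d\xi\,d\tau\\
&\geq\frac2{\pi ab}\int\chi_\eps'(\tau)e^\tau\theta(\tau)^2\,d\tau.
\end{aligned}\ee

As $\varphi$ is smooth with compact support, $A$ is a bounded Lipschitz function of $\log y$, and hence of $\tau$, uniformly in $\xi$, $k$ and $\eps$. So the functions $\theta$ are uniformly bounded and uniformly Lipschitz on $[-1,1]$. Along a sequence $\eps\to0$, they converge there uniformly to some $\theta_*$.

The function
$$\Phi(u)=I_\varphi(u\nu_1,\nu_2)=\int\min\{ue^\tau,1\}\,\theta(\tau)\,d\tau$$
has $\Phi''(u)=-u^{-2}\theta(-\log u)$. Also $\Phi(u)\leq Z(ua,b)$ and $\Phi(1)\to Z(a_0,b_0)$. For fixed small $\delta>0$, it follows that
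\begin{multline*}
\Phi(1+\delta)+\Phi(1-\delta)-2\Phi(1)\\
\leq Z((1+\delta)a_0,b_0)+Z((1-\delta)a_0,b_0)-2Z(a_0,b_0)+o(1).
\end{multline*}
Let $\eps\to0$, divide by $\delta^2$, and let $\delta\to0$. This gives $\theta_*(0)\geq-a_0^2Z_{aa}(a_0,b_0)>0$. Now Lemma \ref{balanced}(c), \eqref{energy-lower} and \eqref{Z3} yield
$$|\varphi|-\alpha-\beta\geq\frac{2\,\theta_*(0)^2}{\pi a_0b_0}\geq V(\rho)-\alpha-\beta,$$
as required.
\end{proof}

When $n=2$, we use the bound on $\cE$ only to keep the densities away from zero.

\begin{lemma}\label{harnack}
If $n=2$, then the densities of Lemma \ref{balanced} satisfy $\nu_1,\,\nu_2\geq1/C$ for all small $\eps$.
\end{lemma}

\begin{proof}
Express $\cE(g)$ by \eqref{douglas}. The integrand is nonnegative because $\chi_\eps$ is nondecreasing. If $t(g,\cdot)\leq0$ on at least half of $S$, then the pairs with $t(g,\xi)\geq1$ and $t(g,\xi')\leq0$ show that $\int t_+\leq1+16\cE(g)$. Otherwise $t(g,\cdot)\geq0$ on at least half of $S$, and the same bound holds for $\int t_-$. Thus
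\be\label{one-sign}\min\Big\{\int_St_+,\ \int_St_-\Big\}\leq1+16\cE(g).\ee

For some $\delta>0$, we have $\varphi\geq\delta$ on $D(\delta)$. By Lemma \ref{balanced}(c), there is $g_1\in D(\delta)$ with $\int_K\cE(g_1k)\,dk\leq C$. The integral $\int_St(g_1k,\xi)\,d\xi$ does not depend on $k$, so the minimum in \eqref{one-sign} is attained by the same sign for all $g=g_1k$. Integrate over $k$, and recall that $J_{g_1}$ is bounded above and below. We find that either
\be\label{mean}\iint(w_2(\xi)-w_1(\zeta))_+\,d\zeta\,d\xi\leq C,\ee
or the same holds with $w_1$ and $w_2$ interchanged. The two equations \eqref{EL1} and \eqref{EL2} are exchanged on replacing $g$ by $g^{-1}$ and $\chi(t)$ by $1-\chi(-t)$, so we may assume \eqref{mean}.

The kernel $\varphi$ is dominated by the indicator of some $D(\rho_1)$. Hence $\log J_g$ is bounded on $\supp\varphi$, and the images of $\varphi\,dg$ under $g\mapsto g\xi$ and $g\mapsto g^{-1}\zeta$ have densities at most $C$. By Lemma \ref{balanced}(b), we also have $\eps\max w_i\geq-o(1)$ and $\eps\min w_i\leq o(1)$.

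At a maximum point $\zeta$ of $w_1$, equation \eqref{EL1} shows that $t(g,g^{-1}\zeta)<\eps$ on a set of $\varphi$-mass at least $\alpha/2$. Therefore $w_2\geq\max w_1-C$ on a subset of $S$ of measure at least $1/C$.

At a minimum point $\xi$ of $w_2$, equation \eqref{EL2} shows that $t(g,\xi)<\eps$ on a set of $\varphi$-mass at least $(|\varphi|-\beta)/2$. Therefore $w_1\leq\min w_2+C$ on a subset of measure at least $1/C$. Restricting \eqref{mean} to the product of these two subsets gives
$$\min w_2\geq\max w_1-C.$$

Finally, at a minimum point $\zeta$ of $w_1$, the right side of \eqref{EL1} is less than $|\varphi|$. So $t(g,g^{-1}\zeta)>-\eps$ for some $g\in\supp\varphi$, which gives $\min w_1\geq\min w_2-C$. We conclude that $\nu_1,\,\nu_2\geq(\max\nu_1)/C\geq a/C$, and $a\to a_0>0$.
\end{proof}

Densities bounded below can be turned into large subsets of $\Hy^2$. The point of the next lemma is that the constant term in the expansion depends only on $|\varphi|$.

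\begin{lemma}\label{transplant}
Let $n=2$ and let $\varphi$ be a compactly supported kernel. Let $\nu_1,\,\nu_2\geq\delta>0$ be continuous densities with integrals $a,\,b\leq1$. Suppose that $\varphi$ is smooth or that $\nu_1$ is constant. Let $X_i$ consist of the points with polar coordinates $(r,\xi)$ about $o$ satisfying $\cosh r\leq L\nu_i(\xi)$. Then, for large $L$,
$$|X_1|=2\pi(La-1),\qquad |X_2|=2\pi(Lb-1),$$
$$T_\varphi(1_{X_1},1_{X_2})=2\pi\big(L\,I_\varphi(\nu_1,\nu_2)-|\varphi|\big)+O(1/L).$$
The threshold for $L$ and the implied constant depend only on $\varphi$ and $\delta$.
\end{lemma}

\begin{proof}
Realize $\Hy^2$ as the hyperboloid $z_0^2-|z'|^2=1$, $z_0>0$, in $\R\times\R^2$. The group $G$ acts transitively on the light cone $\{z_0(1,\xi)\mid z_0>0,\ \xi\in S\}$ by
$$g\big(z_0(1,\xi)\big)=\frac{z_0}{J_g(\xi)}(1,g\xi),$$
and it preserves the measure $2\pi\,dz_0\,d\xi$. For a vector $z$ with $z_0>0$ and $z'\neq0$, put $\hat z=z_0(1,z'/|z'|)$. The map $q\mapsto\hat q$ is a measure preserving bijection from $\Hy^2\setminus\{o\}$ onto the part $z_0>1$ of the cone.

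Let $Y_i$ be the subset $z_0\leq L\nu_i(\xi)$ of the cone. Then $X_i$ corresponds to $Y_i\cap\{z_0>1\}$, which gives the formulas for $|X_i|$. Put
$$f(q)=\int\varphi(g)1_{X_1}(gq)\,dg,\qquad h(z)=\int\varphi(g)1_{Y_1}(gz)\,dg.$$
Then $\int_{X_2}f=T_\varphi(1_{X_1},1_{X_2})$ and $\int_{Y_2}h=2\pi L\,I_\varphi(\nu_1,\nu_2)$.

There is $\delta_1\in(0,\delta)$, depending only on $\delta$ and $\supp\varphi$, such that $f$ and $h$ both equal $|\varphi|$ at all points with zeroth coordinate at most $\delta_1L$. For $L\geq1/\delta_1$, the part $z_0\leq1$ of the cone therefore contributes exactly $2\pi|\varphi|$ to $\int_{Y_2}h$. It remains to show that
\be\label{error}\int_{X_2\cap\{q_0>\delta_1L\}}|f(q)-h(\hat q)|\,dq=O(1/L).\ee

In this region, $q=q_0(1,\eta\xi)$ with $1-\eta=O(L^{-2})$. Define $\Gamma(g,\eta,\xi)=\widehat{g(1,\eta\xi)}$. Then
$$\widehat{gq}=q_0\Gamma(g,\eta,\xi),\qquad g\hat q=q_0\Gamma(g,1,\xi).$$
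The map $\Gamma$ is smooth near the compact set $\supp\varphi\times\{1\}\times S$. It is a submersion in $g$ there, since $G$ is transitive on the cone.

Suppose that $\varphi$ is smooth. A partition of unity and the inverse function theorem show that, for $\eta$ near $1$, the image of $\varphi\,dg$ under $\Gamma(\cdot,\eta,\xi)$ has a density which is jointly smooth in all variables and supported in a fixed compact set. The images for $\eta$ and for $1$ thus differ by $O(1-\eta)$ in total variation. Hence $|f(q)-h(\hat q)|=O(L^{-2})$, and \eqref{error} follows from $|X_2|\leq2\pi L$.

Suppose instead that $\nu_1=a$ is constant. Then membership in $X_1$ or $Y_1$ depends only on the zeroth coordinate, and $(gq)_0=(g\hat q)_0+O(1/L)$. For fixed $g$ and $\xi$, the indicators $1_{X_1}(gq)$ and $1_{Y_1}(g\hat q)$ can differ only when $q_0=LaJ_g(\xi)+O(1/L)$. This again gives \eqref{error}.
\end{proof}

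\begin{lemma}\label{dim2}
If $n=2$ and $(\varphi,\rho)$ is critical, then $V(\rho)\leq|\varphi|$.
\end{lemma}

\begin{proof}
Take $\nu_1,\,\nu_2$ from Lemma \ref{balanced}. Apply Lemma \ref{transplant} first to $\varphi$ with these densities, and then to $1_{D(\rho)}$ with the constant densities $a$ and $b$. The second application produces balls of the same areas as the sets produced by the first. Since $U_\varphi\leq W_\rho$ by Lemma \ref{reduction}(c), we get
$$L\,I_\varphi(\nu_1,\nu_2)-|\varphi|\leq L\,Z(a,b)-V(\rho)+O(1/L).$$
By Lemma \ref{harnack}, this holds uniformly for small $\eps$. Let $\eps\to0$ with $L$ fixed. The two terms containing $L$ as a factor cancel by Lemma \ref{balanced}(a). Letting $L\to\infty$ finishes the proof.
\end{proof}

\subsection*{Conclusion of the Proof}

It remains to produce a critical pair from a supposed counterexample.

\begin{proof}[Proof of Theorem \ref{boundary} and of \eqref{main-bound}]
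We show that $F_\varphi\leq Z_{\rho_0}$ for every kernel $\varphi$ with $|\varphi|=V(\rho_0)>0$. Taking $\varphi=1_D$ then gives Theorem \ref{boundary}, and Lemma \ref{reduction}(c) gives \eqref{main-bound}. At each $(a,b)$, both sides depend continuously on $\varphi\in L^1(G)$. So we may assume that $\varphi$ is smooth, compactly supported and positive on $K$.

We have $Z_\rho(a,b)\geq Z_\rho(1,1)\min\{a,b\}$, and $Z_\rho(1,1)\to\infty$ with $\rho$. Hence there is a least $\rho\geq\rho_0$ such that $F_\varphi\leq Z_\rho$. Suppose that $\rho>\rho_0$.

If $a,\,b>0$ and $b/a\notin(e^{-m\rho},e^{m\rho})$, then
$$F_\varphi(a,b)\leq|\varphi|\min\{a,b\}<Z_{\rho'}(a,b)\quad\mbox{for all }\rho'\in(\rho_0,\rho].$$
By compactness and the minimality of $\rho$, equality $F_\varphi=Z_\rho$ must therefore hold at some point with $a+b=1$ and $e^{-m\rho}<b/a<e^{m\rho}$. Thus $(\varphi,\rho)$ is critical. Lemma \ref{dim3} or Lemma \ref{dim2} now gives $V(\rho)\leq V(\rho_0)$, a contradiction.
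\end{proof}

\section{Equality in the Riesz--Sobolev Bound}

We now determine the extremal triples. The first lemma shows that a set $D$ which is extremal for one admissible pair of volumes is extremal for all of them. Its proof is Hopf's barrier argument.

\begin{lemma}\label{strong}
Let $\varphi=1_D$ with $|D|=V(\rho)$. If $U_\varphi=W_\rho$ at some point of $\cA$, then $U_\varphi=W_\rho$ throughout $\cA$.
\end{lemma}

\begin{proof}
We know from Section \ref{sec-bound} that $U_\varphi\leq W$. Suppose the lemma fails. As $\cA$ is connected, it then contains a closed Euclidean disc on which $U_\varphi<W$ except at a single boundary point $z_1$, where equality holds. Let $z_0$ be the center of this disc and $\ell$ its radius. Let $\Omega$ be an open disc about $z_1$ with $\overline\Omega\subseteq\cA\setminus\{z_0\}$, and put
$$\eta(z)=e^{-N|z-z_0|^2}-e^{-N\ell^2}.$$

On $\overline\Omega$, the quantities $1-|c|$, $Q$, $\lambda_0$ and $1/\lambda_0$ are bounded away from zero. For $\lambda_0/2\leq\lambda\leq2\lambda_0$, the operators $L_\lambda$ are thus uniformly elliptic, and we can fix $N$ so large that $L_\lambda\eta>0$. For all other $\lambda$, the right side of \eqref{strict} is at least a fixed positive multiple of $\lambda+1/\lambda$, while $L_\lambda\eta=O(\lambda+1/\lambda)$. Hence $\psi=-\delta\eta$ satisfies the hypotheses of Lemma \ref{comparison} for small $\delta>0$.

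On the part of $\partial\Omega$ lying in the closed disc, $U_\varphi-W$ is bounded above by a negative constant. On the rest of $\partial\Omega$, we have $\eta<0$. So, for small $\delta$, the function $U_\varphi-W+\delta\eta$ is negative on $\partial\Omega$. It vanishes at $z_1$, contradicting Lemma \ref{comparison}.
\end{proof}

We can now read off the structure of $D$ from very small and very large volumes.

\begin{lemma}\label{kernel-ball}
Let $\varphi=1_D$ with $|D|=V(\rho)$, and suppose $U_\varphi=W_\rho$ on $\cA$. Then, up to null sets, the following hold.
\begin{itemize}
\item[(a)] There are points $p$ and $q$ such that $D$ is left invariant under the stabilizer of $p$ and right invariant under the stabilizer of $q$.
\item[(b)] If $D$ is invariant under $K$ on both sides, then $D=D(\rho)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For small $a>0$, the point $(a,|D|)$ lies in $\cA$, and \eqref{Wa} gives $W(a,|D|)/a\to|D|$ as $a\to0$. Hence there are points $p_j$ and functions $0\leq h_j\leq1$ with $\int h_j\leq|D|$ such that $R_j=R(p_j,\cdot)$ satisfies $\int R_jh_j\to|D|$. Since $0\leq R_j\leq1$ and $\int R_j=|D|$, we have
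$$\int|R_j-h_j|\leq\int(R_j+h_j-2R_jh_j)\to0.$$
It follows that $\int R_j^2\to|D|$.

Let $\varphi_p$ be the orthogonal projection of $\varphi$ onto the functions in $L^2(G)$ that are left invariant under the stabilizer of $p$. Then $\varphi_p(g)=R(p,g^{-1}p)$, so $\|\varphi_p\|_2^2=\int R(p,q)^2\,dq$. The function $p\mapsto\|\varphi_p\|_2$ is continuous and vanishes at infinity. This is clear for smooth, compactly supported kernels, where $R$ vanishes at infinity, and it follows in general because projections are contractions.

Thus a subsequence of $(p_j)$ converges to a point $p$ with $\|\varphi_p\|_2^2=|D|=\|\varphi\|_2^2$, which means that $\varphi=\varphi_p$. Applying the same argument to $D^{-1}$ gives $q$.

(b) We have $(L,L)\in\cA$ for large $L$. Parts (a) and (b) of Lemma \ref{reduction} therefore give $Z_\rho(1,1)\leq F_\varphi(1,1)$. The functional $I_\varphi$ is concave and is unchanged when either density is rotated, so averaging over $K\times K$ shows that $F_\varphi(1,1)=I_\varphi(1,1)$. Hence
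$$\int_{D(\rho)}e(g)\,dg\leq\int_De(g)\,dg,\qquad\mbox{where }\; e(g)=\int_S\min\{J_g,1\}\,d\xi.$$
By \eqref{poisson}, $e(g)$ is twice the visual measure from $o$ of a half-space at distance $\frac12\dist(o,go)$. It is thus a strictly decreasing function of $\dist(o,go)$. Since $|D|=|D(\rho)|$, this forces $D=D(\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Only the statement about equality remains. The value of $T$ does not change when $(X,Y,D)$ is replaced by $(g_1X,g_2Y,g_1Dg_2^{-1})$. Hence the triples described in the theorem attain equality.

Conversely, suppose that equality holds and that $(a,b)=(|X|,|Y|)\in\cA$. By Lemmas \ref{strong} and \ref{kernel-ball}, we may assume after such a replacement that $D=D(\rho)$.

The function $R$ is now invariant under rotation of either variable. Let $f$ be the average of $1_X$ over $K$. Then
$$W(a,b)=T_{1_D}(f,1_Y)\leq\int_0^1W(|\{f>u\}|,b)\,du\leq W(a,b).$$
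The last step is Jensen's inequality, since $W(\cdot,b)$ is concave by \eqref{model}. It is strictly concave near $a$, so $|\{f>u\}|=a$ for a.e.\ $u\in(0,1)$. Thus $f$ is an indicator function, and $X$ is $K$-invariant up to a null set. The same holds for $Y$.

Let $\tilde X=\{g\mid go\in X\}$ and $\tilde Y=\{g\mid go\in Y\}$. The sets $\tilde X$, $\tilde Y$ and $D$ are invariant under $K$ on both sides, and hence under inversion. Therefore
$$T(X,Y,D)=\iint1_D(g)\,1_{\tilde Y}(h)\,1_{\tilde X}((gh)^{-1})\,dg\,dh.$$
By unimodularity, this integral is invariant under cyclic permutations of the three sets. The same is true for the three balls. So each of $\tilde X$ and $\tilde Y$ is the set of isometries in an extremal triple whose radii satisfy the strict triangle inequalities. Lemmas \ref{strong} and \ref{kernel-ball}(b) give $X=B(r)$ and $Y=B(s)$.
\end{proof}

\section{Convolution Norms and Lyapunov Exponents}

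We finish with the short deduction of Theorem \ref{norms} from Theorem \ref{boundary}. Bounding a Lyapunov exponent by the norm of an operator on the boundary is a standard device; see, e.g., \cite{SVW}.

\begin{proof}[Proof of Theorem \ref{norms}]
For $0<\sigma<1$ and $x,\,y\geq0$, we have
$$x^\sigma y^{1-\sigma}=\sigma(1-\sigma)\int_0^\infty\min\{ux,y\}\,u^{-\sigma-1}\,du.$$
Apply Theorem \ref{boundary} to the level sets of $\varphi$ and the densities $u\nu_1$ and $\nu_2$, and integrate. This gives
\be\label{power}\int\varphi(g)\int_S\big(\nu_1(g\xi)J_g(\xi)\big)^\sigma\nu_2(\xi)^{1-\sigma}\,d\xi\,dg\leq c_\sigma a^\sigma b^{1-\sigma},\ee
where $c_\sigma=\int\varphi^*(g)\int_SJ_g^\sigma\,d\xi\,dg$. Replacing $g$ by $g^{-1}$ shows that $c_\sigma=c_{1-\sigma}$.

(a) Let $p'$ be the conjugate exponent, and let $f\in L^{p'}(G)$ and $h\in L^p(G)$ be nonnegative. Put
$$\nu_1=\int_Gf(x)^{p'}\Pi(xo,\cdot)\,dx,\qquad\nu_2=\int_Gh(x)^p\,\Pi(xo,\cdot)\,dx.$$
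By \eqref{poisson} and H\"older's inequality,
$$\int_Gf(gx)h(x)\Pi(xo,\xi)\,dx\leq\big(\nu_1(g\xi)J_g(\xi)\big)^{1/p'}\nu_2(\xi)^{1/p}.$$
Integrating and using \eqref{power}, we get $\langle f,\varphi*h\rangle\leq c_{1/p}\|f\|_{p'}\|h\|_p$. Herz's formula for nonnegative bi-$K$-invariant functions \cite{Herz} states that $c_{1/p}$ is exactly the norm of convolution by $\varphi^*$ on $L^p(G)$.

(b) Recall that $\dist(o,go)=2\log\|g\|$ and $J_g\geq e^{-m\dist(o,go)}$. By \eqref{power}, the operator $f\mapsto\int\varphi(g)\,(f\circ g)J_g^\sigma\,dg$ has norm at most $c_\sigma$ on $L^{1/\sigma}(S)$. Apply its $k$-th power to the constant function $1$. By Jensen's inequality,
$$c_\sigma^k\geq\mathbb E\int_SJ_{g_k\cdots g_1}^\sigma\,d\xi\geq\exp\big(-2m\sigma\,\mathbb E\log\|g_k\cdots g_1\|\big).$$
Thus $2m\gamma(\varphi)\geq-\sigma^{-1}\log c_\sigma\geq(1-c_\sigma)/\sigma$. Letting $\sigma\to0$ and using monotone convergence, we obtain
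\be\label{lyap}2\gamma(\varphi)\geq\int\varphi^*(g)E(g)\,dg,\qquad\mbox{where }\; E(g)=-\frac1m\int_S\log J_g\,d\xi.\ee

With $r=\dist(o,go)$, direct integration gives $E(g)=\log\cosh^2(r/2)$ for $n=2$ and $E(g)=r\coth r-1$ for $n=3$. In both cases, $E(g)=r+O(1)$. If the $g_i$ have the bi-$K$-invariant law $\varphi^*$, then the chain rule for Jacobians gives $\mathbb E\,E(g_k\cdots g_1)=k\int\varphi^*E$. So the right side of \eqref{lyap} is $2\gamma(\varphi^*)$.

Finally, let $n=2$ and $\varphi\leq1/(4\pi v)$. Since $E$ increases with $r$, the right side of \eqref{lyap} is least for the uniform law on $D(\rho)$ with $V(\rho)=4\pi v$. As $V(r)=4\pi\sinh^2(r/2)$, the variable $\cosh^2(r/2)$ is then uniform on $[1,1+v]$. The mean of its logarithm is $(1+1/v)\log(1+v)-1$, and this law attains the stated bound.
\end{proof}

\end{document}
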